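\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\RS{\mathrm{RS}}
\def\sH{\mathsf{H}}
\def\sG{\mathsf{G}}
\def\sY{\mathsf{Y}}
\def\sX{\mathsf{X}}
\def\sU{\mathsf{U}}
\def\cR{\mathcal{R}}
\def\cA{\mathcal{A}}
\def\cZ{\mathcal{Z}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
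\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[The replica-symmetric region]{The exact replica-symmetric region for Ising spin glasses with orthogonally invariant couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising spin glass whose couplings matrix has Haar-distributed eigenvectors, with a general bounded spectrum and a general external field. We show that the replica-symmetric formula bounds the free energy from above at every temperature, and we give a necessary and sufficient condition for equality. The condition is a one-parameter family of inequalities between the R-transform of the spectrum and the mutual information of a scalar Gaussian channel. Outlying eigenvalues are allowed. For the random orthogonal model without field, the condition identifies the critical inverse temperature, which lies between $15.39$ and $15.50$. The main step replaces the conditional second moment by a sharp relative entropy bound for a planted model.
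\end{abstract}

\maketitle

\section{Introduction}

Let $h\in\R^n$, and let $J\in\R^{n\times n}$ be a random symmetric matrix whose law is invariant under orthogonal conjugation. The subject of this paper is the partition function
\begin{equation}\label{eq:Z}
Z=\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\frac12\sigma^\top J\sigma+h^\top\sigma\Big),
\end{equation}
in which the inverse temperature $\beta$ has been absorbed into $J$. Special cases are the Sherrington--Kirkpatrick (S-K) model, the Hopfield model with Gaussian patterns, and the random orthogonal model (ROM), where half of the eigenvalues of $J$ equal $\beta$ and half equal $-\beta$. The replica method predicts a replica-symmetric formula for $n^{-1}\log Z$ above some critical temperature \cite{MPR,CDL,OW}.

Bhattacharya and Sen \cite{BS} proved this formula for $h=0$ and small $\beta$. Fan and Wu \cite{FW} proved it with an external field, for $\beta$ below an unspecified constant depending on the spectrum. Fan, Misiakiewicz, Wang and Wen \cite{FMWW} then obtained the explicit sufficient condition $\|J\|<1/2$. Most recently, a preprint of OpenAI \cite{OAI} has identified the limit of $n^{-1}\log Z$ at all temperatures, for spectra without outliers, as the value of an infinite-dimensional variational problem.

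This leaves the question of when the limit is replica-symmetric. For the S-K model, the convexity of the Parisi functional \cite{AC} makes a first-order condition necessary and sufficient \cite{JT}, and Lopatto \cite{Lop} has shown that for a constant field it reduces to the de Almeida--Thouless (AT) condition. Neither step carries over directly. The spectral term of the functional in \cite{OAI} is convex in the overlap distribution when the R-transform is convex, but the R-transform of the ROM is concave. Moreover, the ROM with $h=0$ satisfies the AT condition at every temperature, although it has a phase transition.

We answer the question for general spectra and fields. The proofs of our main results do not use the results of \cite{OAI}.

\subsection{Model and main results}

\begin{assumption}\label{ass}
We have $J=O^\top DO$, and as $n\to\infty$:
\begin{enumerate}[(a)]
\item $O$ is Haar-distributed on the orthogonal group.
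\item $D$ is deterministic and diagonal, with $\sup_n\|D\|<\infty$. Its empirical spectral law converges weakly to a law $\mu_D$ of positive variance, and its largest eigenvalue converges to a number $\theta$.
\item $h$ is deterministic, and the empirical law of its entries converges in the Wasserstein distance $W_1$ to a law $\mu_H$.
\end{enumerate}
\end{assumption}

This is weaker than the assumptions of \cite{FW} and, apart from the positive variance, of \cite{OAI}. In particular $\theta$ may exceed $d_+=\max\supp(\mu_D)$. Random spectra independent of $O$ are covered by conditioning.

Let $G(\gamma)=\int(\gamma-d)^{-1}\mu_D(\mathrm{d}d)$ for $\gamma>\theta$, and let $x_*=G(\theta+)\in(0,\infty]$. As in \cite{GM}, extend the R-transform beyond $x_*$ by setting
\begin{equation}\label{eq:R}
R(x)=\begin{cases}G^{-1}(x)-1/x,&0<x<x_*,\\ \theta-1/x,&x\ge x_*,\end{cases}
\qquad \cR(x)=\int_0^xR(u)\,du,
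\end{equation}
with $R(0)$ the mean of $\mu_D$. The one-sided derivatives $R'_-\le R'_+$ are positive, and they agree except possibly at $x_*$. Let $\sH\sim\mu_H$ and $\sG,\sG'\sim\mathcal N(0,1)$ be independent. For $q\in[0,1]$ and $r\ge0$, the replica-symmetric functional is
\begin{equation}\label{eq:Psi}
\Psi(q,r)=\E\log2\cosh(\sH+\sqrt r\,\sG)-\frac{(1-q)r}2+\frac q2R(1-q)+\frac12\cR(1-q).
\end{equation}
We call $(q,r)$ a \emph{fixed point} if
\begin{equation}\label{eq:fp}
q=\E\tanh^2(\sH+\sqrt r\,\sG),\qquad qR'_-(1-q)\le r\le qR'_+(1-q).
\end{equation}
When $1-q<x_*$, these are the equations of \cite{FW}, and $\Psi(q,r)$ is the formula proved there for small $\beta$.

At low temperature there may be several fixed points, and we choose among them by a mountain-pass rule. Put $\bar r=1+\sup_{[0,1]}R'_+$ and $\cB=[0,1]\times[0,\bar r]$, and define
\begin{equation}\label{eq:PsiRS}
\Psi_\RS=\max_\Gamma\min_{(q,r)\in\Gamma}\Psi(q,r),
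\end{equation}
where $\Gamma$ ranges over the compact connected subsets of $\cB$ containing $(0,0)$ and $(1,\bar r)$.

\begin{proposition}\label{prop:pass}
The maximum in \eqref{eq:PsiRS} is attained, and every maximizing $\Gamma$ contains a fixed point with $\Psi(q,r)=\Psi_\RS$. In particular, if the fixed point is unique, then $\Psi_\RS$ is the value of $\Psi$ there.
\end{proposition}

Given $r$, let $\mathsf S\in\{\pm1\}$ be independent of $\sG'$, with $\E[\mathsf S\mid\sH,\sG]=\tanh\sY$ for $\sY=\sH+\sqrt r\,\sG$. Consider the conditional mutual information
\[
I_r(\lambda)=I\big(\mathsf S;\sqrt\lambda\,\mathsf S+\sG'\mid\sY\big)=\lambda-\E\log\frac{\cosh(\sY+\lambda\mathsf S+\sqrt\lambda\,\sG')}{\cosh\sY}.
\]

\begin{definition}
A fixed point $(q,r)$ is \emph{stable} if, with $\chi=1-q$,
\begin{equation}\label{eq:stable}
I_r\big(R(\chi)-R(x)\big)\ge\frac12\int_x^\chi uR'(u)\,du\qquad\text{for all }x\in[0,\chi].
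\end{equation}
\end{definition}

Letting $x\uparrow\chi$ in \eqref{eq:stable} gives the AT condition, and taking $x=0$ implies that the replica-symmetric entropy is nonnegative. Our main result is that the whole family of inequalities is exactly what is needed.

\begin{theorem}\label{thm:main}
Suppose Assumption \ref{ass} holds. If some stable fixed point satisfies $\Psi(q,r)=\Psi_\RS$, then almost surely
\[
\lim_{n\to\infty}\frac1n\log Z=\Psi_\RS.
\]
Otherwise $\limsup_nn^{-1}\log Z<\Psi_\RS$ almost surely. In particular, if \eqref{eq:fp} has a unique solution $(q,r)$, then $n^{-1}\log Z\to\Psi(q,r)$ if and only if \eqref{eq:stable} holds.
\end{theorem}

There is also a statement for each fixed point separately, which involves no selection rule. Let $\pi_r$ be the law of $(\sH,\mathsf S)$. Let $Z_\delta$ be the sum \eqref{eq:Z} restricted to those $\sigma$ with $W_1(n^{-1}\sum_i\delta_{(h_i,\sigma_i)},\pi_r)\le\delta$. For a constant field, this simply constrains the magnetization.

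\begin{theorem}\label{thm:local}
Suppose Assumption \ref{ass} holds, and let $(q,r)$ be any fixed point. If it is stable, then almost surely
\[
\lim_{\delta\downarrow0}\liminf_{n\to\infty}\frac1n\log Z_\delta=\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac1n\log Z_\delta=\Psi(q,r).
\]
If it is not stable, then the second of these limits is strictly less than $\Psi(q,r)$.
\end{theorem}

When there are several fixed points and $\Psi_\RS$ is not attained, the unconstrained free energy might still equal $\Psi$ at a lower stable fixed point. Deciding this requires a comparison with the free energy at other magnetizations, where replica symmetry may be broken, and we give no scalar criterion for it.

\begin{corollary}\label{cor:zero}
Suppose also that $\mu_H=\delta_0$. Then $n^{-1}\log Z$ converges to the annealed value $\log2+\cR(1)/2$ if and only if the fixed point $(0,0)$ is stable. For the ROM, this holds exactly when $\beta\le\beta_c$, where $\beta_c^2=a(a+1)$ and $a$ is the largest number such that
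\begin{equation}\label{eq:rom}
\lambda-\E\log\cosh(\lambda+\sqrt\lambda\,\sG)\ge\frac14\log\Big(1+2\lambda-\frac{\lambda^2}a\Big)\qquad\text{for all }\lambda\in[0,a].
\end{equation}
Moreover $15.39<\beta_c<15.50$.
\end{corollary}

This confirms the static transition temperature $1/\beta_c\approx0.065$ found by the replica method \cite{MPR,CDL}.

\begin{corollary}\label{cor:all}
Suppose also that $xR'_-(x)\le1$ for all $x\in(0,1]$. Then, whatever $\mu_H$ is, $n^{-1}\log Z\to\Psi_\RS$ almost surely, and $\Psi_\RS$ is the largest value of $\Psi$ at a fixed point. The hypothesis holds whenever $\theta-\min\supp(\mu_D)\le1$.
\end{corollary}

The last condition contains that of \cite{FMWW}, and the hypothesis itself is much weaker in the standard examples. It covers $\beta\le3.3$ for the ROM, compared with $\beta<1/2$ in \cite{FMWW}. It covers $\beta\le1$ for the S-K model, and $\beta(1+\sqrt\alpha)\le1$ for the Gaussian Hopfield model with $\alpha n$ patterns. These last two ranges are the known annealed regions at $h=0$ (see \cite{CCM} for the second).

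As a complement, Appendix \ref{app:outliers} removes the no-outlier hypothesis from the all-temperature theorem of \cite{OAI}.

\subsection{Overview of the proof}

For the upper bound, we prove a bound with one step of replica symmetry breaking, valid for an arbitrary set of configurations. Its replica-symmetric case gives $\limsup n^{-1}\log Z\le\Psi_\RS$. Expanding it around breaking parameter $1$ shows that \eqref{eq:stable} is necessary.

This one-step bound is close to a special case of the upper bound in \cite{OAI}. Like that bound, it rests on the contact-point method of Mourrat \cite{Mou} and on identities obtained by rotating $O$. The device of fixing the magnetization to gain concavity is from \cite{OAI,BM}. Our proof needs no ultrametricity, because the required signs follow from four identities of Ghirlanda--Guerra type \cite{GG}.

For the lower bound, we follow Bolthausen \cite{Bol} and Fan and Wu \cite{FW} in conditioning on an approximate solution $m$ of the TAP equations, computed by the memory-free algorithm of \cite{CO}. We then show that the band of configurations around $m$, in the spirit of \cite{Sub}, has its annealed free energy. Instead of a second moment, we bound the relative entropy between a planted law of $O$ and the Haar law. The link between planting and the annealed region is known in other models \cite{CKPZ,Chen}.

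The new ingredient is a planted model that can be differentiated exactly. The planted vector is given an angular Gaussian law, which is transported by an explicit flow on the orthogonal group. The relative entropy then satisfies a Hamilton--Jacobi equation at contact points, and \eqref{eq:stable} is the condition that makes it $o(n)$.

Section \ref{sec:prelim} collects preliminaries. Sections \ref{sec:upper} and \ref{sec:lower} prove the upper and lower bounds, and Section \ref{sec:proof} combines them. The corollaries are proved in Appendix \ref{app:cor}.

\subsection*{Notation}
We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. The entropy of a $\pm1$ variable with mean $m$ is $\ent(m)$. For $S\subset\{\pm1\}^n$, $Z(S)$ is the sum \eqref{eq:Z} restricted to $S$. Constants $C$ do not depend on $n$.

\section{Preliminaries}\label{sec:prelim}

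\subsection{The R-transform and block spectra}

For $0<x<x_*$, let $\sU=(G^{-1}(x)-\mathsf D)^{-1}$ with $\mathsf D\sim\mu_D$. Then $\E\sU=x$ and
\begin{equation}\label{eq:Rprime}
R'(x)=\frac1{x^2}-\frac1{\E\sU^2}=\frac{\Var\sU}{x^2\,\E\sU^2}.
\end{equation}
The first expression also gives $R'_-(x_*)$. Thus $R'$ is positive and bounded on $[0,1]$, and it is continuous except for a possible upward jump at $x_*$. If uniformly compactly supported laws converge weakly and the corresponding values of $\theta$ converge, then the functions \eqref{eq:R} converge pointwise. Being monotone, they converge uniformly on $[0,1]$.

We say that $D$ has \emph{block spectrum} if it takes fixed distinct values $d_1,\dots,d_k$ on blocks of coordinates of sizes $n_a$, with $n_a/n\to\rho_a>0$. For $v\in\R^n$ we then write $v_a$ for its part in block $a$, and $i\in a$ for a coordinate of that block.

Rounding and shifting the quantiles of $\mu_D$ gives block spectra $D^+$ and $D^-$ with the following properties. With eigenvalues in decreasing order, for each fixed $p$ and large $n$,
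\begin{equation}\label{eq:sandwich}
\lambda_i(D^+)\ge\lambda_i(D),\qquad\lambda_i(D^-)\le\lambda_{i+p}(D).
\end{equation}
As the mesh tends to zero, their norms stay bounded, their limit laws tend to $\mu_D$, and their top eigenvalues tend to $\theta$ and $d_+$ respectively. So on $[0,1]$ the R-transform of $D^+$ tends uniformly to $R$, and that of $D^-$ tends uniformly to a continuous function that equals $R$ up to $x_*$.

For a block spectrum, $t\in[0,1]$ and $x>0$, put
\[
\phi_a(t,x)=\frac1{tR(tx)+1/x-td_a},\qquad U_t(x)=xR(tx),
\]
and set $\phi_a(t,0)=0$. The $\phi_a$ are the unique positive numbers such that $\sum\rho_a\phi_a=x$ and $1/\phi_a+td_a$ does not depend on $a$. It follows that $\partial_x\phi_a=\phi_a^2/\sum\rho_b\phi_b^2$ and
\begin{equation}\label{eq:U}
U_t(x)=\sum_a\rho_ad_a\phi_a,\qquad U_t'(x)=\frac{\sum\rho_ad_a\phi_a^2}{\sum\rho_a\phi_a^2},\qquad\partial_t\cR(tx)=U_t(x),\qquad\partial_t\big(tR(tx)\big)=U_t'(x).
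\end{equation}
Also $U_t''$ is a positive multiple of the covariance of $d_a$ and $\phi_a$ under weights proportional to $\rho_a\phi_a^2$. Since $\phi_a$ is nondecreasing in $d_a$, \emph{the function $U_t$ is convex}.

\begin{lemma}\label{lem:algebra}
Let $x_a,o_a\ge0$, $x=\sum\rho_ax_a$, and $\Delta=\Delta_{ab}=t(d_a-d_b)$. In each statement, the hypothesis is assumed for all pairs with $d_a>d_b$.
\begin{enumerate}[(a)]
\item If $x_a-x_b=\Delta x_ax_b$, then $x_a=\phi_a(t,x)$.
\item If $x_a-x_b\ge\Delta x_ax_b$, then $\sum\rho_ad_ax_a\ge U_t(x)$.
\item If $x_a-x_b=\Delta x_ax_b$ and $o_a-o_b\le\Delta(x_ao_b+x_bo_a)$, then $\sum\rho_ad_ao_a\le U_t'(x)\sum\rho_ao_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x=0$, then (a) and (b) are trivial and (c) is Chebyshev's association inequality. Let $x>0$. In (a), no $x_a$ can vanish, and $1/x_a+td_a$ is constant. In (b), if $x_b\ge\phi_b$ and $d_a>d_b$, then $1/x_a\le1/x_b-\Delta\le1/\phi_a$. So $x_a-\phi_a$ has mean zero and changes sign at most once as $d_a$ increases, from negative to nonnegative. This gives (b). In (c), we have $1-\Delta x_b=x_b/x_a$ and $1+\Delta x_a=x_a/x_b$, so the hypothesis reads $o_a/x_a^2\le o_b/x_b^2$. Apply Chebyshev's inequality with weights $\rho_ax_a^2$, and use \eqref{eq:U}.
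\end{proof}

\subsection{Concentration}

The Haar measure on $\mathbb{SO}(n)$ satisfies log-Sobolev and Poincar\'e inequalities with constant $C/n$ in the Frobenius metric \cite[Section 4.4]{AGZ}. These apply to all the free energies below, because their laws do not depend on $\det O$: one may change the sign of the first row of $O$, together with the first coordinate of any Gaussian vector paired with $O\sigma$.

In particular, let $X=\log\sum_\xi\exp(\xi^\top J\xi/2+\psi(\xi))$, where the sum is over a deterministic finite set of vectors with $|\xi|^2\le n$ and $\psi$ is deterministic. Then $X$ is $n\|D\|$-Lipschitz in $O$, so for a universal constant $C$,
\begin{equation}\label{eq:conc}
\log\E e^{s(X-\E X)}\le Cs^2n\|D\|^2\qquad(s\in\R).
\end{equation}
By Borel--Cantelli, it therefore suffices to prove our theorems for expectations.

\begin{lemma}\label{lem:contact}
Let $\cA_n(s)$ be smooth random functions on a fixed interval around $0$, with $\cA_n''\ge-C$ and $\sup_s\Var\cA_n(s)\to0$. Suppose that $\E\cA_n(s)+\E\cA_n(-s)-2\E\cA_n(0)\le2As^2$. Then $\E\cA_n''(0)\le2A$ and $\E|\cA_n'(0)-\E\cA_n'(0)|\to0$.
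\end{lemma}
\begin{proof}
The first claim follows by letting $s\to0$. Up to an error $Cs$, $\cA_n'(0)$ lies between the left and right difference quotients with step $s$. These concentrate, and their means differ by at most $2As$. Let $n\to\infty$ and then $s\to0$.
\end{proof}

\subsection{Scalar functions}

Let $L(r,b)=\E\log2\cosh(b+\sqrt r\,\sG)$ and $m_r(b)=\partial_bL(r,b)$. For $m\in[-1,1]$, put
\[
\ell(r,m)=\inf_b\{L(r,b)-bm\}.
\]
Then $\ell(r,\pm1)=0$. For $|m|<1$, let $b(r,m)$ be the minimizer. The concavity in the next lemma is the replica-symmetric case of results in \cite{OAI,BM}.

\begin{lemma}\label{lem:scalar}
For $|m|<1$, the function $\ell(\cdot,m)$ is strictly concave, $2\partial_r\ell=\partial_b^2L(r,b(r,m))\in(0,1]$, and $|\partial_rb|\le1$. For all $m\in[-1,1]$ and $h\in\R$,
\begin{equation}\label{eq:gap}
hm+\ell(r,m)\le L(r,h)-\tfrac12(m-m_r(h))^2.
\end{equation}
\end{lemma}
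\begin{proof}
Let $\kappa=\partial_b^2L=\E\sech^2(b+\sqrt r\,\sG)$. The heat equation gives
\[
2\partial_r\ell=\kappa,\qquad\partial_rb=-\frac{\partial_b\kappa}{2\kappa},\qquad4\partial_r^2\ell=\kappa\,\partial_b^2\log\kappa.
\]
We have $|\partial_b\kappa|\le2\kappa$. Also $\partial_b^2\log\kappa=(v-r)/r^2$, where $v$ is the variance of the density proportional to $\sech^2(y)e^{-(y-b)^2/2r}$. Since $\sech^2$ is strictly log-concave, the Brascamp--Lieb inequality gives $v<r$. For \eqref{eq:gap}, take $b=h+m-m_r(h)$ and use $\kappa\le1$.
\end{proof}

We use two standard facts about a bounded vector $\xi$ observed through $\sqrt\lambda\,\xi+z$, with $z$ standard Gaussian, possibly together with other data \cite{GSV,PP}. If $\Sigma$ is the posterior covariance, then
\begin{equation}\label{eq:immse}
\partial_\lambda(\text{mutual information})=\tfrac12\E\Tr\Sigma,\qquad\partial_\lambda\E\Tr\Sigma=-\E\|\Sigma\|_F^2.
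\end{equation}
Let $\iota(m,\lambda)$ be this mutual information for a $\pm1$ variable of mean $m$, so that $I_r(\lambda)=\E\,\iota(\tanh\sY,\lambda)$. It is concave in $m$ and lies in $[0,\ent(m)]$. Hence it is continuous in $m$, uniformly in $\lambda$. By \eqref{eq:immse}, $I_r$ is increasing and concave, with $2I_r'(0)=\chi$ and $2I_r''(0)=-\E\sech^4\sY$ at a fixed point.

Given $\chi\in(0,1]$, define
\begin{equation}\label{eq:K}
K(x)=\frac12\int_x^\chi\big(R(\chi)-R(u)\big)du,\qquad K^*(\lambda)=\min_{x\in[0,\chi]}\Big\{\frac{\lambda x}2+K(x)\Big\}.
\end{equation}

\begin{lemma}\label{lem:stable}
A fixed point is stable if and only if $I_r\ge K^*$ on $[0,\infty)$. A stable fixed point satisfies $\chi\le x_*$ and $R'_-(\chi)\,\E\sech^4\sY\le1$.
\end{lemma}
\begin{proof}
The function $K$ is convex. For $\lambda=R(\chi)-R(x)$, the minimum in \eqref{eq:K} is attained at $x$ and equals the right side of \eqref{eq:stable}. For $\lambda\ge R(\chi)-R(0)$, $K^*$ is constant while $I_r$ increases. This proves the equivalence. Since $2(K^*)'(\lambda)=\chi-\lambda/R'_-(\chi)+o(\lambda)$, comparing expansions at $\lambda=0$ gives the last inequality. If $x_*<x<\chi$, then \eqref{eq:stable} reads $I_r(\lambda)\ge\frac12\log(1+\chi\lambda)$ with $\lambda=1/x-1/\chi$. This is false, because a non-Gaussian input of mean conditional variance $\chi$ does not achieve the Gaussian capacity.
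\end{proof}

\subsection{Proof of Proposition \ref{prop:pass}}

Hausdorff limits of compact connected sets are connected, so the maximum is attained. Away from the possible kink at $1-q=x_*$,
\[
2\partial_r\Psi=q-\E\tanh^2(\sH+\sqrt r\,\sG),\qquad2\partial_q\Psi=r-qR'(1-q).
\]
Let $\Gamma$ be a maximizer, and suppose that $\Gamma_0=\{z\in\Gamma:\Psi(z)=\Psi_\RS\}$ contains no fixed point. The corner $(1,\bar r)$ is a strict local maximum of $\Psi$ on $\cB$, and so is $(0,0)$ unless it is a fixed point. Since $\Gamma$ is connected, neither of these corners is in $\Gamma_0$.

Near each point of $\Gamma_0$ there is a coordinate direction, not leaving $\cB$, in which $\Psi$ grows at a rate bounded below. Increase $q$ if $q=0$ or $r=\bar r$, increase $r$ if $q=1$, and decrease $q$ if $r=0$. At an interior point, use whichever condition in \eqref{eq:fp} fails. A partition of unity gives a continuous vector field $\nu$, vanishing at the two corners, such that for small $s>0$ the map $z\mapsto z+s\nu(z)$ sends $\cB$ into itself and strictly increases $\Psi$ on a fixed neighborhood of $\Gamma_0$. For small $s$, the minimum of $\Psi$ on the image of $\Gamma$ then exceeds $\Psi_\RS$, a contradiction. \qed

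\section{Upper bound}\label{sec:upper}

\subsection{One step of replica symmetry breaking}

Fix $\zeta\in(0,1)$. Let $g,g'$ be independent standard Gaussian vectors, and let $\E'$ be the expectation over primed variables only. For nonempty $S\subset\{\pm1\}^n$, put
\[
f_S(r,\lambda)=\frac1{n\zeta}\E\log\E'\Big(\sum_{\sigma\in S}e^{(\sqrt r\,g+\sqrt\lambda\,g')^\top\sigma}\Big)^\zeta.
\]
For any $2^n$ nonnegative numbers, $(\sum a_\sigma)^\zeta\le\sum a_\sigma^\zeta\le2^{n(1-\zeta)}(\sum a_\sigma)^\zeta$. Therefore
\begin{equation}\label{eq:subadd}
f_S(r,\lambda)\le f_S(r,0)+\zeta\lambda/2+(\zeta^{-1}-1)\log2.
\end{equation}

\begin{proposition}\label{prop:1rsb}
Fix $0<w\le x\le y\le1$ with $y=\zeta+(1-\zeta)w$. Uniformly in $S$,
\[
\frac1n\E\log\sum_{\sigma\in S}e^{\sigma^\top J\sigma/2}\le\sup_{r,\lambda\ge0}\Big\{f_S(r,\lambda)-\frac{xr+y\lambda}2\Big\}+\frac{\cR(x)+(y-x)R(x)-(1-\zeta)\cR(w)}{2\zeta}+o(1).
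\]
\end{proposition}

Take $w=x=1-q$, apply \eqref{eq:subadd}, and let $\zeta\uparrow1$. This gives the replica-symmetric bound
\begin{equation}\label{eq:rsbound}
\frac1n\E\log\sum_{\sigma\in S}e^{\sigma^\top J\sigma/2}\le\sup_{r\ge0}\Big\{f_S(r,0)-\frac{(1-q)r}2\Big\}+\frac{qR(1-q)+\cR(1-q)}2+o(1).
\end{equation}
It is also uniform in $q\in[0,1]$, because the supremum is nondecreasing in $q$ and the next term is continuous.

\begin{proof}[Proof of Proposition \ref{prop:1rsb}]
By \eqref{eq:sandwich}, we may assume that $D$ has block spectrum. Let $z,z'$ be two more independent standard Gaussian vectors, and write $v=O\sigma$. For small $\eta>0$ and $p=(\alpha_a,\tau_a,\tau_a')_{a\le k}\in[0,2\eta]^{3k}$, define
\[
\cH(\sigma)=\sum_a\Big(\frac{td_a+\alpha_a}2|v_a|^2+(\tau_az_a+\tau_a'z_a')^\top v_a\Big)+(\sqrt r\,g+\sqrt\lambda\,g')^\top\sigma,
\]
\[
\cZ=\sum_{\sigma\in S}e^{\cH(\sigma)},\qquad\cA=\frac1{n\zeta}\log\E'\cZ^\zeta,\qquad F(t,r,\lambda,p)=\E\cA.
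\]
Let $\la\cdot\ra$ be the Gibbs average over independent replicas $v^1,v^2,\dots$, and let $[X]=\E'(X\cZ^\zeta)/\E'\cZ^\zeta$. If $\phi$ depends on $j$ replicas and $\cH$ is perturbed in the direction $V$, then the derivative of $[\la\phi\ra]$ is
\begin{equation}\label{eq:diff}
\Big[\Big\la\phi\cdot\Big(\sum_{l\le j}V(v^l)-(j-\zeta)V(v^{j+1})\Big)\Big\ra\Big]-\zeta[\la\phi\ra][\la V\ra].
\end{equation}
Write $\partial_i$ and $\partial_{ij}$ for this derivative when $V=v_i$ and $V=v_iv_j$. For $i\in a$, Gaussian integration by parts replaces $z_i$ by $\tau_a\partial_i$ under $\E$. It also shows that $[\la z_i'\phi\ra]$ is $\tau_a'$ times the first term of \eqref{eq:diff} with $V=v_i$.

Define
\[
u=\la v\ra,\quad P=\la vv^\top\ra,\quad N=uu^\top,\qquad\bar u=[u],\quad\bar P=[P],\quad\bar N=\bar u\bar u^\top,
\]
\[
c_a=\frac{\E[\la|v_a|^2\ra]}{n_a},\qquad s_a=\frac{\E[|u_a|^2]}{n_a},\qquad\bar s_a=\frac{\E|\bar u_a|^2}{n_a},
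\]
\[
w_a=c_a-s_a,\qquad y_a=c_a-(1-\zeta)s_a,\qquad o_a=\zeta\bar s_a,\qquad x_a=y_a-o_a.
\]
Then $0\le w_a\le x_a\le y_a$ and $\zeta c_a=x_a+o_a-(1-\zeta)w_a$. Each coordinate of $\nabla_pF$ is at most $1$ in absolute value, and
\begin{equation}\label{eq:Fder}
2\partial_tF=\sum_a\frac{n_a}nd_ac_a,\qquad2\partial_rF=\sum_a\frac{n_a}nx_a,\qquad2\partial_\lambda F=\sum_a\frac{n_a}ny_a.
\end{equation}

\smallskip\noindent{\bf The contact point.} With $w$ regarded as the function $(y-\zeta)/(1-\zeta)$ of $y$, set
\[
\cE_t(x,y)=\zeta^{-1}\big(U_t(x)+(y-x)U_t'(x)-(1-\zeta)U_t(w)\big).
\]
Since $U_t$ is convex, $\cE_t$ is nondecreasing in both variables on the convex set $\{0\le w\le x\le y\}$. By \eqref{eq:U}, $\frac12\int_0^1\cE_t(x,y)dt$ is the second term in the proposition.

Fix $\eps>0$, $p^\circ=(\eta,\dots,\eta)$ and $A=2\sqrt{3k}/\eta$. Over $t\in[0,1]$, $r,\lambda\ge0$ and $p$, maximize
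\[
F(t,r,\lambda,p)-\frac{xr+y\lambda}2-\frac12\int_0^t\cE_{t'}(x,y)dt'-\eps t-A|p-p^\circ|^2.
\]
As in \eqref{eq:subadd}, $F\le C+\sqrt r+\zeta\lambda/2$. Since $x>0$ and $y>\zeta$, the maximum is attained with $r,\lambda$ bounded independently of $n,\eta,S$. The choice of $A$ gives $|p-p^\circ|\le\eta/2$.

It suffices to show that $t=0$ at the maximum, for small $\eta$ and large $n$. Indeed, comparison with the point $(1,0,0,p^\circ)$ then proves the proposition up to an error $\eps+C\eta$. Suppose instead that $t>0$ along sequences in which first $n\to\infty$ and then $\eta\to0$. At these maxima,
\begin{equation}\label{eq:contact}
2\partial_tF\ge\cE_t(x,y)+2\eps,\qquad2\partial_rF\le x,\qquad2\partial_\lambda F\le y.
\end{equation}
From now on all quantities are evaluated at the maximum. We write $\approx$ for equality up to $o(1)$ as $n\to\infty$ with $\eta$ fixed.

\smallskip\noindent{\bf Concentration.} Integration by parts gives $[|z'|^2]\le n+\sqrt n\,[|z'|^2]^{1/2}$, so $[|z'|^2]\le Cn$. The Gaussian and Haar Poincar\'e inequalities then give $\Var\cA\le C/n$.

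Consider a coordinate of $p$, and let $V$ be the term of $\cH$ that it multiplies. The first derivative of $\cA$ in this coordinate is $[\la V\ra]/n$. The second derivative is at least $\zeta([\la V^2\ra]-[\la V\ra]^2)/n$. By Lemma \ref{lem:contact},
\begin{equation}\label{eq:three}
\frac{|v_a|^2}{n_a}-c_a,\qquad\frac{z_a'^\top v_a}{n_a\tau_a'}-y_a,\qquad\frac{z_a^\top v_a}{n_a\tau_a}-x_a\qquad\text{tend to $0$ in $L^1(\E[\la\cdot\ra])$.}
\end{equation}

Under $[\cdot]$, the pair $(g',z')$ has density proportional to $e^{-(|g'|^2+|z'|^2)/2}\cZ^\zeta$. The mean Hessian in $z'$ of minus its logarithm is a Fisher information matrix, hence positive semidefinite. This Hessian is $I-\zeta T(P-N)T$, where $T$ is diagonal with entries $\tau_a'\ge\eta/2$. Therefore
\begin{equation}\label{eq:fisher}
\|\bar P-[N]\|\le4/(\zeta\eta^2).
\end{equation}
Thus replacing $[N]$ by $\bar P$ costs only $O(\sqrt n)$ in Frobenius norm. In particular, the matrix $(\partial_i\bar u_j)=\bar P-(1-\zeta)[N]-\zeta\bar N$ equals $\zeta(\bar P-\bar N)$ up to such an error.

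\smallskip\noindent{\bf Overlap identities.} Fix two blocks $a\ne b$. Write $\sum^*=(n_an_b)^{-1}\sum_{i\in a,j\in b}$, and for matrices $X,Y$ put $\{X,Y\}=\sum^*\E[X_{ij}Y_{ij}]$. Multiply $z_a'^\top v_a^1$ in turn by $(v_b^1)^\top v_b^2$, by $(v_b^2)^\top v_b^3$ and by $(v_b^1)^\top\bar u_b$. Computing each mean both by \eqref{eq:three} and by integration by parts gives
\begin{gather}
\{P,P\}-(2-\zeta)\{P,N\}\approx-(1-\zeta)s_as_b\approx2\{P,N\}-(3-\zeta)\{N,N\},\label{eq:inner}\\
\textstyle\sum^*\E\,\bar u_j\big[\la v_i^2v_j\ra-(1-\zeta)u_iP_{ij}\big]\approx y_a\bar s_b.\notag
\end{gather}
By \eqref{eq:diff}, the last relation says that
\begin{equation}\label{eq:mixed}
\textstyle\sum^*\E\,\bar u_j\partial_i\bar P_{ij}=\sum^*\E\,\bar u_j\partial_{ij}\bar u_i\approx y_a\bar s_b-\zeta\{\bar P,\bar N\}.
\end{equation}

Next, \eqref{eq:three} shows that $\tau_a^{-1}\sum^*\E z_i\bar P_{ij}\bar u_j$ and $\tau_a^{-1}\sum^*\E z_i\bar u_i\bar u_j^2$ are both $\approx x_a\bar s_b$. Integrate by parts in $z_i$. Use \eqref{eq:mixed} for the first, and the identity $\sum_{i\in a}\partial_i\bar u_i=[\la z_a'^\top v_a\ra]/\tau_a'-\zeta|\bar u_a|^2$ for the second. The two expressions become, up to $o(1)$,
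\[
y_a\bar s_b-\zeta\{\bar P,\bar N\}+\zeta\{\bar P,\bar P-\bar N\}\qquad\text{and}\qquad y_a\bar s_b-\zeta\{\bar N,\bar N\}+2\zeta\{\bar P-\bar N,\bar N\}.
\]
Since $y_a-x_a=\zeta\bar s_a$, we obtain
\begin{equation}\label{eq:outer}
\{\bar P,\bar P\}-2\{\bar P,\bar N\}\approx-\bar s_a\bar s_b\approx2\{\bar P,\bar N\}-3\{\bar N,\bar N\}.
\end{equation}
Eliminating variables in \eqref{eq:inner} and \eqref{eq:outer} yields the two signs that we need:
\begin{equation}\label{eq:signs}
\begin{aligned}
Q&\triangleq\{P,P\}-s_as_b\approx\frac{3-\zeta}{1-\zeta}\{P-N,P-N\}\ge0,\\
\bar Q&\triangleq\{\bar P,\bar P\}-\bar s_a\bar s_b\approx3\{\bar P-\bar N,\bar P-\bar N\}\ge0.
\end{aligned}
\end{equation}

\smallskip\noindent{\bf Rotation identities.} For $i\in a$ and $j\in b$, rotate $O$ so that $\dot v_j=v_i$ and $\dot v_i=-v_j$. This preserves the Haar measure. The derivative of $v_i^1v_j^2$ is $v_i^1v_i^2-v_j^1v_j^2$. The derivative of $\cH$ is $-\Delta v_iv_j$, with $\Delta=t(d_a-d_b)$, plus terms proportional to $p$. So for $X=\bar P$, $[N]$ or $\bar N$,
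\[
\textstyle\sum^*\E(X_{ii}-X_{jj})=\Delta\sum^*\E\,\partial_{ij}X_{ij}+O(\eta).
\]
Here the terms proportional to $p$ have been bounded by Cauchy--Schwarz, using $\E[|z|+|z'|]\le C\sqrt n$. By \eqref{eq:diff} and \eqref{eq:three}--\eqref{eq:fisher}, together with \eqref{eq:mixed}, we get up to errors $O(\eta)+o(1)$
\begin{align*}
c_a-c_b&=\Delta\big(c_ac_b-(1-\zeta)\{P,P\}-\zeta\{\bar P,\bar P\}\big),\\
s_a-s_b&=\Delta\big(c_as_b+c_bs_a-(2-\zeta)\{P,N\}-\zeta\{\bar P,\bar P\}\big),\\
\bar s_a-\bar s_b&=\Delta\big(y_a\bar s_b+y_b\bar s_a-2\zeta\{\bar P,\bar N\}\big).
\end{align*}
Pass to subsequential limits as $n\to\infty$ and then $\eta\to0$. Substituting the first relations in \eqref{eq:inner} and \eqref{eq:outer} gives
\[
w_a-w_b=\Delta(w_aw_b+\zeta Q),\qquad o_a-o_b=\Delta(x_ao_b+x_bo_a-\zeta^2\bar Q),\qquad x_a-x_b=\Delta x_ax_b.
\]
By \eqref{eq:signs}, Lemma \ref{lem:algebra} applies to $(w_a)$, $(x_a)$ and $(o_a)$. Put $x'=\sum\rho_ax_a$ and $y'=\sum\rho_ay_a$. Since $\sum\rho_ac_a=1$, we have $y'=\zeta+(1-\zeta)\sum\rho_aw_a$. The lemma gives
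\[
\sum_a\rho_ad_ac_a=\frac1\zeta\sum_a\rho_ad_a\big(x_a+o_a-(1-\zeta)w_a\big)\le\cE_t(x',y').
\]
By \eqref{eq:Fder} and \eqref{eq:contact}, $x'\le x$ and $y'\le y$, so the right side is at most $\cE_t(x,y)$. This contradicts the first inequality in \eqref{eq:contact}.
\end{proof}

\subsection{Necessity of stability}

\begin{proposition}\label{prop:necessary}
Let $(q,r)$ be a fixed point. Let $S_n\subset\{\pm1\}^n$ be nonempty sets such that $n^{-1}\sum_i\delta_{(h_i,\sigma_i)}\to\pi_r$ in $W_1$, uniformly over $\sigma\in S_n$, possibly along a subsequence. Then, along that subsequence,
\[
\limsup_nn^{-1}\E\log Z(S_n)\le\Psi(q,r),
\]
and the inequality is strict if $(q,r)$ is not stable.
\end{proposition}
\begin{proof}
Put $b_s(h)=b(s,m_r(h))$. By Lemma \ref{lem:scalar}, $b_s$ is continuous and $|b_s(h)-h|\le|s-r|$. The function
\[
W(s)=\E\big[\sH\,m_r(\sH)+\ell(s,m_r(\sH))\big]
\]
is strictly concave, with $W(r)=\E L(r,\sH)$ and $2W'(r)=\chi$. So $W(s)-\chi s/2$ has its unique maximum at $s=r$, and it decreases at least linearly at infinity.

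Both $n^{-1}h^\top\sigma$ and $n^{-1}\sum_ib_s(h_i)\sigma_i$ converge uniformly on $S_n$. Insert the second of these in the exponent defining $f_{S_n}$, and then enlarge the sum to the whole cube. This gives
\[
\E[\sH\,m_r(\sH)]+\limsup_nf_{S_n}(s,\lambda)\le W_\zeta(s,\lambda),
\]
where
\[
W_\zeta(s,\lambda)=\E\big[(\sH-b_s(\sH))m_r(\sH)\big]+\frac1\zeta\E\log\E'\Big(2\cosh\big(b_s(\sH)+\sqrt s\,\sG+\sqrt\lambda\,\sG'\big)\Big)^\zeta.
\]
The functions $f_S$ are uniformly Lipschitz, and the supremum in Proposition \ref{prop:1rsb} may be restricted to a fixed compact set. So we may use $W_\zeta$ in that proposition and in \eqref{eq:rsbound}. Since $W_\zeta(s,0)=W(s)$, \eqref{eq:rsbound} gives the first claim.

Now suppose that $I_r(\lambda_0)<K^*(\lambda_0)$ for some $\lambda_0$, and put $w=2I_r'(\lambda_0)\in(0,\chi]$. By concavity of $I_r$,
\begin{equation}\label{eq:violate}
\sup_{\lambda\ge0}\{I_r(\lambda)-w\lambda/2\}=I_r(\lambda_0)-w\lambda_0/2<K(w).
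\end{equation}
Apply Proposition \ref{prop:1rsb} with this $w$ and with $\zeta=1-\eps$, so that $y=1-\eps(1-w)$. Take $x=\chi$ if $q>0$, and $x=y$ if $q=0$; in the latter case $r=0$. In both cases the spectral term equals
\[
\tfrac12\big(qR(\chi)+\cR(\chi)\big)-\eps K(w)+o(\eps).
\]
Differentiating in $\zeta$ at $\zeta=1$ gives, uniformly in $a\in\R$ and in bounded $\lambda$,
\[
\zeta^{-1}\log\E'\big(2\cosh(a+\sqrt\lambda\,\sG')\big)^\zeta=\log2\cosh a+\frac\lambda2-\eps\Big(\frac\lambda2-\iota(\tanh a,\lambda)\Big)+O(\eps^2).
\]
Hence for $\lambda\le(4\log2)/w$,
\[
W_\zeta(s,\lambda)-\frac{y\lambda}2=W(s)+\eps\Big(\E\,\iota\big(\tanh(b_s(\sH)+\sqrt s\,\sG),\lambda\big)-\frac{w\lambda}2\Big)+O(\eps^2).
\]
For larger $\lambda$ and $\eps\le1/2$, the left side is at most $W(s)$, by the one-spin case of \eqref{eq:subadd}. As $\eps\to0$, the supremum over $s$ therefore localizes at $s=r$, where the expectation of $\iota$ is $I_r(\lambda)$. The resulting bound is
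\[
\Psi(q,r)+\eps\Big(\sup_{\lambda\ge0}\{I_r(\lambda)-w\lambda/2\}-K(w)\Big)+o(\eps).
\]
By \eqref{eq:violate}, this is less than $\Psi(q,r)$ for small $\eps$.
\end{proof}

\section{Lower bound}\label{sec:lower}

The goal of this section is the following result.

\begin{proposition}\label{prop:lower}
If $(q,r)$ is a stable fixed point, then $\liminf_nn^{-1}\E\log Z_\delta\ge\Psi(q,r)$ for every $\delta>0$.
\end{proposition}

\subsection{The planted model}

\begin{proposition}\label{prop:planted}
Let $D$ have block spectrum. Let $S_n\subset\R^n$ be a finite set on which a group of orthogonal matrices acts transitively, and suppose that $|\xi|^2/n\to\chi\in(0,1]$ on $S_n$. Let $\xi^*$ be uniform on $S_n$, and put $I^n(\lambda)=n^{-1}I(\xi^*;\sqrt\lambda\,\xi^*+g)$. Suppose that for some $\kappa\ge0$,
\[
\liminf_nI^n(\lambda)\ge K^*(\lambda)-\kappa\qquad\text{for all }\lambda\ge0.
\]
Then there is a universal constant $C$ such that, for any functions $\psi:S_n\to\R$,
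\[
\frac1n\E\log\sum_{\xi\in S_n}e^{\xi^\top J\xi/2+\psi(\xi)}\ge\frac{\log|S_n|+\E\psi(\xi^*)}n+\frac{\cR(\chi)}2-C\|D\|\sqrt\kappa-o(1).
\]
\end{proposition}

\begin{proof}
Rescale $S_n$ so that $|\xi|^2=n$, and replace $D$ by $\chi D$. This replaces $K(x)$ by $K(\chi x)$, and $I^n(\lambda)$ by $I^n(\lambda/\chi)+o(1)$. So we may assume $\chi=1$.

\smallskip\noindent{\bf The planted law.} Put $c_a=\phi_a(t,1)$, and let $B=B_t$ be diagonal with entries $B_a=1/c_a$. Then $B_0=I$, $\sum\rho_ac_a=1$, and $\dot B_a=U_t'(1)-d_a$. The vector $\sqrt n\,B^{-1/2}g/|B^{-1/2}g|$ has density
\[
p_t(v)=(\det B)^{1/2}(v^\top Bv/n)^{-n/2}
\]
with respect to the uniform law on the sphere of radius $\sqrt n$. Under this law, $|v_a|^2/n_a\to c_a$ and $v^\top Bv/n\to1$.

Draw $\xi^*$ uniformly. Then draw $O$ with density $p_t(O\xi^*)$ relative to the Haar measure, and put $v^*=O\xi^*$. For $\tau\in[0,2\eta]^k$, observe $O$ together with
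\[
Y=\sqrt\lambda\,\xi^*+g,\qquad Y_a=\tau_av_a^*+z_a.
\]
The likelihood ratio of these data, relative to a Haar matrix and independent standard Gaussians, is
\[
\cZ=\frac1{|S_n|}\sum_\xi p_t(v)\exp\Big(\sqrt\lambda\,Y^\top\xi-\frac{\lambda n}2+\sum_a\Big(\tau_aY_a^\top v_a-\frac{\tau_a^2}2|v_a|^2\Big)\Big),\qquad v=O\xi.
\]
Until the last step of the proof, $\E$ refers to this planted model and $\la\cdot\ra$ to the posterior. By Bayes' rule, $v^*$ is exchangeable with the replicas. Let
\[
\Phi(t,\lambda,\tau)=n^{-1}\E\log\cZ,\qquad u=\la v\ra,\qquad q_a=\E|u_a|^2/n_a.
\]
Then $\Phi(0,\lambda,0)=\lambda/2-I^n(\lambda)$, and by \eqref{eq:immse},
\[
2\partial_\lambda\Phi=\sum_a\frac{n_a}nq_a,\qquad\partial_{\tau_a}\Phi=\tau_a\frac{n_a}nq_a.
\]
Our aim is to show that
\begin{equation}\label{eq:KLgoal}
\limsup_n\Phi(1,0,0)\le\kappa.
\end{equation}

The planted laws for different $t$ are coupled by a flow. Let $\Omega=-\frac12\dot BB^{-1}$, with entries $\omega_a$. Start from a Haar matrix $O_0$ and solve
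\begin{equation}\label{eq:flow}
\dot O_t=X_t(O_t\xi^*)\,O_t,\qquad X_t(v)=(\Omega vv^\top-vv^\top\Omega)/n.
\end{equation}
The matrix $X_t(v)$ is antisymmetric, and $X_t(v)v=\Omega v-(v^\top\Omega v/n)v$. So $O_t\xi^*$ is the normalization of $B_t^{-1/2}O_0\xi^*$, and it has density $p_t$. The flow commutes with right multiplication by the stabilizer of $\xi^*$. Hence $O_t$ has the planted law.

The vector field in \eqref{eq:flow} is $C$-Lipschitz in Frobenius norm, so the map $O_0\mapsto O_t$ is $C$-Lipschitz too. Given $\xi^*$, the Poincar\'e inequalities in $(O_0,g,z)$ thus yield $\Var(n^{-1}\log\cZ)\le C/n$ for bounded $\lambda$. By transitivity, the conditional law of $\log\cZ$ does not depend on $\xi^*$. So the same bound holds unconditionally.

\smallskip\noindent{\bf The contact point.} Put
\[
k_t(x)=\tfrac12\big((1-x)U_t'(1)-U_t(1)+U_t(x)\big).
\]
This function is convex and nonincreasing on $[0,1]$, and $\int_0^1k_t(x)dt=K(x)$ by \eqref{eq:U}. For $\eps>0$, define
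\[
\Xi(t,\lambda)=\max_{x\in[0,1]}\Big\{\frac{\lambda(1-x)}2-\int_t^1k_{t'}(x)dt'-\eps(1-x)^2\Big\}.
\]
The maximizer $\hat x$ is unique, so $\Xi$ is $C^1$, with $\partial_t\Xi=k_t(\hat x)$ and $2\partial_\lambda\Xi=1-\hat x$. Also $\Xi(1,0)=0$ and $\Xi(0,\lambda)\ge\lambda/2-K^*(\lambda)-\eps$.

With $\tau^\circ=(\eta,\dots,\eta)$ and $A=2\sqrt k/\eta$, maximize
\[
\Phi(t,\lambda,\tau)-\Xi(t,\lambda)-\eps t-\eps^2\lambda-A|\tau-\tau^\circ|^2.
\]
Since $\Phi\le\lambda/2+C$ and $\Xi\ge\lambda/2-C$, the maximum is attained with $\lambda\le C/\eps^2$. Also $|\tau-\tau^\circ|\le\eta/2$. If $t=0$ there, then the hypothesis and the uniform Lipschitz continuity of $I^n$ give $\Phi(1,0,0)\le\kappa+2\eps+C\eta+o(1)$.

So \eqref{eq:KLgoal} follows if, for each small $\eps$, we rule out sequences of maxima with $t>0$ in which $n\to\infty$ and then $\eta\to0$. At such maxima,
\begin{equation}\label{eq:contact2}
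\partial_t\Phi\ge k_t(\hat x)+\eps,\qquad2\partial_\lambda\Phi\le1-\hat x+2\eps^2.
\end{equation}

\smallskip\noindent{\bf Concentration of the overlaps.} This step is the usual argument for Bayes-optimal models, as in \cite{Bar}. Let $\Sigma_a$ be the posterior covariance of $v_a$. At the maximum, $\partial_{\tau_a}^2\Phi\le2A$. By \eqref{eq:immse}, $\partial_{\tau_a}^2\Phi\ge2\tau_a^2\E\|\Sigma_a\|_F^2/n$. Hence, for fixed $\eta$,
\[
\E\big\la\big((v_a^1)^\top v_a^2-|u_a|^2\big)^2\big\ra=\E\|\Sigma_a\|_F^2+2\E u_a^\top\Sigma_au_a=O(n^{3/2}).
\]
For fixed $(\xi^*,O,g,z)$, the function $\tau_a\mapsto n^{-1}\log\cZ$ has second derivative at least $-3$. By Lemma \ref{lem:contact}, its derivative
\[
M=n^{-1}\big\la z_a^\top v_a+2\tau_a(v_a^*)^\top v_a-\tau_a|v_a|^2\big\ra
\]
concentrates in $L^1$. Put $Q=|u_a|^2/n\in[0,1]$. Bayes' rule and integration by parts in $z_a$ give $\E M=\tau_a\E Q$ and
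\[
\E MQ=\tau_a\E Q^2+2\tau_an^{-2}\E u_a^\top\Sigma_au_a.
\]
So $\tau_a\Var Q\le\Cov(M,Q)\to0$. Consequently $(v_a^1)^\top v_a^2/n_a-q_a\to0$ in $L^2$, and the same holds with $v^*$ in place of $v^2$.

\smallskip\noindent{\bf The Hamilton--Jacobi equation.} Apply the rotation used in Section \ref{sec:upper} to the Haar integral of $\cZ u_iu_j$, keeping $Y$ and the $Y_a$ fixed. The derivative of $\log p_t(v)$ is $-\Delta v_iv_j/(v^\top Bv/n)$, where $\Delta=t(d_a-d_b)$. The terms containing $\tau$ contribute $O(\eta)$. Averaging over $i\in a$ and $j\in b$, we find in the limit that
\[
q_a-q_b=\Delta(c_aq_b+c_bq_a-q_aq_b).
\]
Also $c_a-c_b=\Delta c_ac_b$. So the nonnegative numbers $x_a=c_a-q_a$ satisfy $x_a-x_b=\Delta x_ax_b$. By Lemma \ref{lem:algebra}(a), $x_a=\phi_a(t,x')$ with $x'=1-\sum\rho_aq_a$.

Now differentiate $\Phi$ in $t$ using the coupling \eqref{eq:flow}. The explicit dependence of $\cZ$ on $t$ contributes nothing, because $\cZ$ is a probability density. The motion of $O$ contributes
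\[
-\frac1n\E\Big\la\frac{v^\top BX_t(v^*)v}{v^\top Bv/n}\Big\ra+O(\eta),
\]
where the error again collects the terms containing $\tau$. By the concentration of the overlaps, the limit of $\partial_t\Phi$ is
\begin{equation}\label{eq:dt}
\Big(\sum\rho_aB_aq_a\Big)\Big(\sum\rho_a\omega_aq_a\Big)-(1-x')\sum\rho_a\omega_aB_aq_a.
\end{equation}
We have $\sum\rho_a\omega_ac_a=\frac12\frac d{dt}\sum\rho_ac_a=0$. If $x'>0$, then $1/x_a-B_a$ does not depend on $a$, so $B_aq_a=1-B_ax_a$ is proportional to $x_a$. The product in \eqref{eq:dt} is therefore $-x'\sum\rho_a\omega_aB_aq_a$. The same is true if $x'=0$, since then $q_a=c_a$. Thus \eqref{eq:dt} equals
\[
-\sum\rho_a\omega_aB_aq_a=\frac12\sum\rho_a\big(U_t'(1)-d_a\big)(c_a-x_a)=k_t(x').
\]
The second inequality in \eqref{eq:contact2} gives $x'\ge\hat x-2\eps^2$ in the limit, so $k_t(x')\le k_t(\hat x)+C\eps^2$. For small $\eps$ this contradicts the first inequality in \eqref{eq:contact2}. This proves \eqref{eq:KLgoal}.

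\smallskip\noindent{\bf Return to the Haar law.} Take $t=1$, $\lambda=0$ and $\tau=0$. Let $X$ be the log-partition function in the proposition. Apply the Gibbs variational principle with the posterior as trial measure. The mean relative entropy of the posterior with respect to the uniform law is $\E\log p_1(v^*)-n\Phi(1,0,0)$, which is at most $\E\log p_1(v^*)$. So under the planted law,
\[
\E X-\log|S_n|-\E\psi(\xi^*)\ge\E\Big[\frac12(v^*)^\top Dv^*-\log p_1(v^*)\Big]=\frac n2\Big(R(1)-\sum\rho_a\log B_a\Big)+o(n).
\]
The last bracket equals $\cR(1)$. Indeed, $tR(t)-\sum\rho_a\log B_a(t)$ vanishes at $t=0$ and has derivative $U_t(1)$.

Finally, the planted law of $O$ has relative entropy $\KL=n\Phi(1,0,0)$ with respect to the Haar law. By \eqref{eq:conc} and the entropy inequality, the mean of $X$ under the planted law exceeds its Haar mean by at most
\[
\inf_{s>0}\frac{\KL+Cs^2n\|D\|^2}s=2\|D\|\sqrt{Cn\KL}.
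\]
Together with \eqref{eq:KLgoal}, this completes the proof.
\end{proof}

\subsection{AMP for the TAP equations}

A \emph{query} reveals $Ox$ or $O^\top x$, for a vector $x$ determined by the earlier answers and by randomness independent of $O$. After $p$ queries, $O$ is known on a subspace $V$ of dimension at most $p$. Conditionally, it maps $V^\perp$ to $(OV)^\perp$ by a Haar-distributed isometry \cite[Lemma 4]{RSF}.

\begin{lemma}\label{lem:amp}
Let $(q,r)$ be stable and let $\eps>0$. A bounded number of queries determine a vector $m\in(-1,1)^n$ with the following properties. The empirical law of $(h_i,m_i)$ converges in probability, in $W_1$, to the law of $(\sH,\tanh\sY)$. With probability tending to one,
\[
n^{-1}m^\top Jm\ge qR(\chi)+r\chi-\eps.
\]
\end{lemma}

The algorithm is that of \cite{CO,FW}, with an added component along the top eigenvector that is needed when $\chi=x_*$. The analysis is the conditioning argument of \cite{RSF,Fan}.

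\begin{proof}
If $r=0$, then $q=0$ and $\sH=0$, and we take $m=0$. Suppose $r>0$, and put $f(h,y)=\chi^{-1}\tanh(h+y)-y$. At the argument $(\sH,\sqrt r\,\sG)$,
\[
\E\partial_yf=0,\qquad\delta_*\triangleq\E f^2=q/\chi^2-r,\qquad\E(\partial_yf)^2=\chi^{-2}\E\sech^4\sY-1>0.
\]
Let $\gamma=R(\chi)+1/\chi$. By Lemma \ref{lem:stable}, $G(\gamma)=\chi$ and $R'_-(\chi)<\chi^{-2}$. So by \eqref{eq:Rprime}, the function $\Lambda_*(d)=(\chi(\gamma-d))^{-1}-1$ is centered in $L^2(\mu_D)$, with variance
\[
\kappa_*=\frac{\chi^2R'_-(\chi)}{1-\chi^2R'_-(\chi)}.
\]
The inequality $R'_-(\chi)\E\sech^4\sY\le1$ is equivalent to $\kappa_*\E(\partial_yf)^2\le1$. The inequality $r\ge qR'_-(\chi)$ is equivalent to $\kappa_*\delta_*\le r$, and by \eqref{eq:fp} it is an equality unless $\gamma=\theta$.

Choose a bounded continuous $\Lambda$, close to $\Lambda_*$ in $L^2(\mu_D)$, with mean zero and variance $\kappa\in(0,\kappa_*]$. Put $\tau^2=r-\kappa\delta_*$. Order the entries of $D$ so that the first is the largest, and let $g=\sqrt n\,O^\top e_1$. With $g_0$ an independent standard Gaussian vector, iterate
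\[
y^0=\tau g+\sqrt{r-\tau^2}\,g_0,\qquad x^j=f(h,y^{j-1}),\qquad s^j=Ox^j,\qquad y^j=\tau g+O^\top\Lambda(D)s^j.
\]

\smallskip\noindent{\bf State evolution.} We claim that the rows of $(h,g,y^0,\dots,y^j)$ converge empirically, in probability, to $(\sH,\sG_0,\sY_0,\dots,\sY_j)$, where $\sY_i=\tau\sG_0+\tilde\sY_i$. Here $\sH$, $\sG_0\sim\mathcal N(0,1)$, $\tilde\sY_0\sim\mathcal N(0,r-\tau^2)$ and $(\tilde\sY_1,\dots,\tilde\sY_j)\sim\mathcal N(0,\kappa\Sigma_j)$ are independent. The matrix $\Sigma_j=(\E\sX_i\sX_l)_{i,l\le j}$, with $\sX_i=f(\sH,\sY_{i-1})$, is nonsingular. We claim also that the entries of $D$ and the rows of $(s^1,\dots,s^j)$ converge jointly to $\mu_D\otimes\mathcal N(0,\Sigma_j)$. The convergence includes second moments of all coordinates except $h$. Note that each $\sY_i$ has variance $\tau^2+\kappa\delta_*=r$.

The case $j=0$ is clear, so suppose the claim holds for $j$. At that point $O$ is known on the span $V$ of $g$ and the vectors $x^i$ and $y^i-\tau g$, $1\le i\le j$. Since $\E\partial_yf=0$, Stein's lemma shows that each $x^i$ with $i\le j+1$ is asymptotically orthogonal to $g$ and to all $y^l-\tau g$. So the spanning vectors have a nonsingular limiting Gram matrix, and
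\[
x^{j+1}=\sum_{i\le j}\alpha_ix^i+x^\perp+o(\sqrt n),\qquad x^\perp\perp V,
\]
where the $\alpha_i$ are the regression coefficients of $\sX_{j+1}$ on $\sX_1,\dots,\sX_j$. The residual variance $\varsigma$ is positive, because $\sY_j$ has a nondegenerate Gaussian component independent of $(\sH,\sY_0,\dots,\sY_{j-1})$.

Conditionally, $Ox^\perp$ is uniform on a sphere in $(OV)^\perp$. Up to $o(\sqrt n)$, it is thus a fresh $\mathcal N(0,\varsigma I)$ vector. Since $\Lambda$ is centered, $\Lambda(D)Ox^\perp$ is asymptotically orthogonal to $OV$ and to $s^{j+1}$. So $O^\top\Lambda(D)Ox^\perp$ is, up to $o(\sqrt n)$, a fresh $\mathcal N(0,\kappa\varsigma I)$ vector. This proves the claim for $j+1$.

\smallskip\noindent{\bf Convergence.} The covariances $c_j=\E\sY_j\sY_{j-1}$ satisfy $c_1=\tau^2$ and $c_{j+1}=T(c_j)$, where
\[
T(c)=\tau^2+\kappa\,\E f(\sH,\mathsf W)f(\sH,\mathsf W')
\]
and $\mathsf W,\mathsf W'$ are centered Gaussians with variance $r$ and covariance $c$. By the Hermite expansion, $T$ is increasing and strictly convex on $[0,r]$. Also $T(r)=r$ and $T'(r)=\kappa\E(\partial_yf)^2\le1$. Hence $T(c)>c$ on $[0,r)$, and $c_j\uparrow r$.

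Take $m=\tanh(h+y^{j-1})=\chi(x^j+y^{j-1})$. It has the required empirical law. For large $j$, it is close in normalized Euclidean norm to $\chi(x^j+y^j)$, and
\[
O(x^j+y^j)=(I+\Lambda(D))s^j+\tau\sqrt n\,e_1.
\]
So as $n\to\infty$ and then $j\to\infty$, $n^{-1}m^\top Jm$ tends to $\chi^2\big(\delta_*\E[\mathsf D(1+\Lambda(\mathsf D))^2]+\tau^2\theta\big)$, where $\mathsf D\sim\mu_D$. As $\Lambda\to\Lambda_*$, this tends to
\[
\delta_*\big(\gamma\chi^2(1+\kappa_*)-\chi\big)+\chi^2(r-\kappa_*\delta_*)\gamma=\gamma q-\delta_*\chi=qR(\chi)+r\chi.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

Fix $\eps>0$, take $m$ from Lemma \ref{lem:amp}, and take $D^-$ as in \eqref{eq:sandwich} with mesh $\eps$. We write $o_\eps$ for any quantity that tends to zero as $n\to\infty$ and then $\eps\to0$.

Split the indices into a bounded number of cells according to the value of $(h_i,m_i)$. Use intervals of length $\eps$ for $m_i$. For $h_i$, use intervals of length $\eps$ in $[-1/\eps,1/\eps]$ together with the two tails. In each cell, prescribe the number of $+1$ spins so that their mean is as close as possible to the mean of $m$. Let $S$ be the resulting set of configurations, and let $\tilde m$ be the mean of the uniform law on $S$. Then $|\tilde m-m|^2/n=o_\eps$. For small $\eps$, with probability tending to one, every $\sigma\in S$ is counted in $Z_\delta$.

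Make two more queries to reveal $J\tilde m$, and condition on all the answers. Since $n^{-1}\log Z_\delta$ is bounded below, it is enough to bound its conditional mean along sequences of outcomes for which the conclusions of Lemma \ref{lem:amp} hold. Passing to a subsequence, we may assume that $1-|\tilde m|^2/n$ converges to some $\chi'=\chi+o_\eps$.

Write $\sigma=\tilde m+\xi$. Permutations within cells act transitively on $S-\tilde m$, and $|\xi|^2=n-|\tilde m|^2$ there. A uniform element $\xi^*$ has mean zero and covariance at most $2I$. We have
\[
\tfrac12\sigma^\top J\sigma+h^\top\sigma=\tfrac12\tilde m^\top J\tilde m+h^\top\tilde m+(J\tilde m+h)^\top\xi+\tfrac12\xi^\top J\xi.
\]

Let $V$ be the revealed subspace, of dimension at most a constant $p$, and let $\Pi$ be the projection onto $V$. Let $J^-$ be an orthogonally invariant matrix with spectrum $D^-$, independent of the answers. The compressions of $J$ and $J^-$ to $V^\perp$ are both invariant in law under the orthogonal group of $V^\perp$. By interlacing and \eqref{eq:sandwich}, the eigenvalues of the first dominate those of the second. Coupling their eigenvectors gives
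\[
\tfrac12\xi^\top J\xi\ge\tfrac12\xi^\top J^-\xi-C\sqrt n\,|\Pi\xi|.
\]
We apply Proposition \ref{prop:planted} to $J^-$ and $S-\tilde m$, with
\[
\psi(\xi)=(J\tilde m+h)^\top\xi-C\sqrt n\,|\Pi\xi|,\qquad\E\psi(\xi^*)\ge-C\sqrt{2pn}.
\]

To check its hypothesis, note that $\log|S|=\sum_i\ent(\tilde m_i)+o(n)$. Subadditivity of conditional entropy then gives, uniformly in $\lambda$,
\[
I^n(\lambda)\ge\frac1n\sum_i\iota(\tilde m_i,\lambda)-o(1)\ge I_r(\lambda)-o_\eps\ge K^*(\lambda)-o_\eps.
\]
Since $\chi\le x_*$, the R-transform of $D^-$ is within $o_\eps$ of $R$ on $[0,\chi']$. So the function \eqref{eq:K} built from $D^-$ and $\chi'$ is at most $K^*+o_\eps$, as one sees by evaluating at $\min(x,\chi')$ for the minimizer $x$ of $K^*$. The hypothesis therefore holds with $\kappa=o_\eps$. We conclude that
\[
\frac1n\E\log Z_\delta\ge\E\ent(\tanh\sY)+\E[\sH\tanh\sY]+\frac{qR(\chi)+r\chi}2+\frac{\cR(\chi)}2-o_\eps.
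\]
Now $\ent(\tanh\sY)=\log2\cosh\sY-\sY\tanh\sY$ and $\E[\sqrt r\,\sG\tanh\sY]=r\chi$. So the right side is $\Psi(q,r)-o_\eps$. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By a diagonal argument, $\lim_\delta\limsup_nn^{-1}\E\log Z_\delta$ is attained along a subsequence of $n$ with $\delta=\delta_n\to0$. Apply Proposition \ref{prop:necessary} to these sets, and combine it with Proposition \ref{prop:lower} and \eqref{eq:conc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F=\limsup_nn^{-1}\E\log Z$, and work along a subsequence that attains it. Sort the entries of $h$, split them into $\lceil\sqrt n\rceil$ consecutive groups of nearly equal size, and replace each entry by its group mean. The quantile functions of $h$ converge in $L^1$, so this changes $h$ by $o(n)$ in $\ell_1$-norm, which affects none of our limits.

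A \emph{slice} is a set of configurations with a prescribed mean spin in each group. There are $e^{o(n)}$ slices. By \eqref{eq:conc}, some slice $S_n$ satisfies $n^{-1}\E\log Z(S_n)\to F$. Let $m\in[-1,1]^n$ be its vector of group means. Using one Lagrange multiplier for each group,
\[
\frac{h^\top m}n+f_{S_n}(r,0)\le W_n(r)\triangleq\frac1n\sum_i\big(h_im_i+\ell(r,m_i)\big).
\]
By Lemma \ref{lem:scalar}, $W_n$ is concave, and $q_n(r)=1-2W_n'(r)$ is continuous with values in $[0,1]$. Consider the curve
\[
\Gamma_n^\circ=\{(q,0):0\le q\le q_n(0)\}\cup\{(q_n(r),r):0\le r\le\bar r\}.
\]
For each $(q,r)\in\Gamma_n^\circ$, the point $r$ maximizes $W_n(s)-(1-q)s/2$ over $s\ge0$. So \eqref{eq:rsbound} and \eqref{eq:gap} give, uniformly on $\Gamma_n^\circ$,
\begin{equation}\label{eq:curve}
F\le\Psi(q,r)-\frac1{2n}\sum_i\big(m_i-m_r(h_i)\big)^2+o(1).
\end{equation}
Join the endpoint of $\Gamma_n^\circ$ to $(1,\bar r)$ along the side $r=\bar r$, on which $\Psi$ increases with $q$. Let $\Gamma$ be a subsequential Hausdorff limit of the completed curves. It is admissible in \eqref{eq:PsiRS}, and $\Psi\ge F$ on $\Gamma$. Hence $F\le\Psi_\RS$.

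If a stable fixed point satisfies $\Psi(q,r)=\Psi_\RS$, then Proposition \ref{prop:lower} gives the matching lower bound, along the full sequence.

Conversely, suppose that $F=\Psi_\RS$. Then $\Gamma$ is a maximizer in \eqref{eq:PsiRS}. By Proposition \ref{prop:pass}, it contains a fixed point $(q,r)$ with $\Psi(q,r)=F$. Since $r<\bar r$, this point is a limit of points of $\Gamma_n^\circ$. Then \eqref{eq:curve} forces $n^{-1}\sum_i(m_i-m_r(h_i))^2\to0$. So the empirical law of $(h_i,\sigma_i)$ converges to $\pi_r$, uniformly on $S_n$. By Proposition \ref{prop:necessary}, $(q,r)$ is stable. The almost sure statements follow from \eqref{eq:conc}.
\end{proof}

\appendix

\section{Proofs of the corollaries}\label{app:cor}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $(q,r)$ be a fixed point and put $V(\lambda)=2I_r'(\lambda)$. Posterior variances of a spin are at most $1$, so \eqref{eq:immse} gives $V'\ge-V$ and hence
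\begin{equation}\label{eq:mmse}
V(\lambda)\ge\chi e^{-\lambda}.
\end{equation}
The hypothesis gives $R(\chi)-R(x)\le\log(\chi/x)$, so $V(R(\chi)-R(x))\ge x$. Multiplying by $R'(x)/2$ and integrating gives \eqref{eq:stable}. Thus every fixed point is stable. The first claims follow from Proposition \ref{prop:pass}, Theorem \ref{thm:main} and Proposition \ref{prop:lower}.

If $\theta-\min\supp(\mu_D)\le1$, then $x_*>1$. For independent copies $\sU,\sU'$ of the variable in \eqref{eq:Rprime}, we have $|\sU-\sU'|\le\sU\sU'$. Therefore
\[
\Var\sU\le\tfrac12\E\,\sU\sU'(\sU+\sU')=x\,\E\sU^2,
\]
which is the inequality $xR'(x)\le1$.
\end{proof}

For the S-K model, $R(x)=\beta^2x$ up to $x_*=1/\beta$. For the Hopfield model, $R(x)=\alpha\beta/(1-\beta x)$ up to $x_*=1/(\beta(1+\sqrt\alpha))$. In both cases $R'$ is nondecreasing up to $x_*$ and $R'_-(x_*)=x_*^{-2}$, so the hypothesis of Corollary \ref{cor:all} holds when $x_*\ge1$. For the ROM,
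\begin{equation}\label{eq:romR}
R(x)=\frac{\sqrt{1+4\beta^2x^2}-1}{2x},\qquad x=\frac{R(x)}{\beta^2-R(x)^2}.
\end{equation}
With $c=(1+4\beta^2x^2)^{-1/2}$, we get $xR'(x)=\beta c\sqrt{(1-c)/(1+c)}$. This is largest at $c=(\sqrt5-1)/2$, where it is less than $0.301\beta$. So the hypothesis holds for $\beta\le3.3$.

\begin{proof}[Proof of Corollary \ref{cor:zero}]
Jensen's inequality gives $f_S(r,0)\le n^{-1}\log|S|+r/2$. So \eqref{eq:rsbound} with $q=0$ yields
\[
n^{-1}\E\log Z(S)\le n^{-1}\log|S|+\cR(1)/2+o(1).
\]
Thus the free energy is at most $\Psi(0,0)=\log2+\cR(1)/2$, and the configurations not counted in $Z_\delta$ have strictly smaller free energy. The first claim now follows from Theorem \ref{thm:local}.

For the ROM, let $a=R(1)$, so that $\beta^2=a(a+1)$. By \eqref{eq:romR}, with $\lambda=a-R(x)$,
\[
\frac12\int_x^1uR'(u)\,du=\frac12\int_{a-\lambda}^a\frac{s\,ds}{\beta^2-s^2}=\frac14\log\Big(1+2\lambda-\frac{\lambda^2}a\Big).
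\]
So stability is \eqref{eq:rom}, which is a closed condition and is monotone in $a$. Taking $\lambda=a$ and using $I_0<\log2$ forces $a<15$. Hence $\beta_c<\sqrt{240}<15.50$.

It remains to verify \eqref{eq:rom} for $a=14.9$, which gives $\beta_c\ge\sqrt{236.91}>15.39$.

On $[0,3.2]$ we use $I_0(\lambda)\ge(1-e^{-\lambda})/2$, which follows from \eqref{eq:mmse}. The derivative of
\[
2(1-e^{-\lambda})-\log(1+2\lambda-\lambda^2/a)
\]
has the sign of $1+2\lambda-\lambda^2/a-e^\lambda(1-\lambda/a)$. The latter is concave on $[0,3.2]$, vanishes at $0$, and has positive slope there. So the displayed function first increases and then decreases. It is zero at $\lambda=0$ and exceeds $1.918-1.905$ at $\lambda=3.2$, so it is nonnegative throughout.

On $[3.2,a]$ we use the Bhattacharyya bound $I_0(\lambda)\ge(1-e^{-\lambda/2})\log2$, which follows from $\ent(m)\le\sqrt{1-m^2}\,\log2$. It gives $e^{4I_0(\lambda)}\ge16-44.4e^{-\lambda/2}$. So it suffices to show that
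\[
0.1+(a-\lambda)^2/a\ge44.4\,e^{-\lambda/2}.
\]
For $\lambda\ge12.2$, the right side is below $0.1$. On $[3.2,12.2]$, the function $(a-\lambda)^2e^{\lambda/2}$ is log-concave and exceeds $677$ at both endpoints, while $44.4a<662$.
\end{proof}

\section{Outliers at all temperatures}\label{app:outliers}

This appendix is not used above. We rely here on the following result of \cite{OAI} (its main theorem and external-field extension). Suppose that Assumption \ref{ass} holds and that the extreme eigenvalues of $D$ converge to the edges of $\supp(\mu_D)$. Then $n^{-1}\E\log Z$ converges, and for $h=0$ its limit is
\begin{equation}\label{eq:oai}
\log2+\inf_p\Big\{S(p)+\frac12\int_0^1R\Big(1-s-\int_0^1(p(u)-s)_+du\Big)ds\Big\}.
\end{equation}
Here $p$ ranges over nondecreasing functions from $(0,1)$ to $[0,1]$, and $S$ is an explicit functional that does not depend on the spectrum.

\begin{theorem}
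Under Assumption \ref{ass} alone, $n^{-1}\log Z$ converges almost surely to a constant. For $h=0$, the limit is \eqref{eq:oai} with $R$ given by \eqref{eq:R}.
\end{theorem}
\begin{proof}
Let $D$ and $D'$ be diagonal with norms at most $M$. Suppose that they have the same largest entry, in position $1$, and that they agree outside a coordinate subspace $E\ni e_1$ of dimension $k$. Let $\mathcal N$ be an $\eps$-net of the unit sphere of $E$, with $|\mathcal N|\le(3/\eps)^k$. For $u\in\mathcal N$, let $D_u$ be a conjugate of $D$ by an orthogonal map of $E$ that takes $e_1$ to $u$.

Given $v$ with $|v|^2=n$, choose $u\in\mathcal N$ within $\eps$ of the direction of the projection of $v$ onto $E$. Then $v^\top D'v\le v^\top D_uv+2M\eps^2n$. Writing $Z_D$ for the partition function with matrix $D$, we get $Z_{D'}\le e^{M\eps^2n}\sum_uZ_{D_u}$. Each $Z_{D_u}$ has the law of $Z_D$. By \eqref{eq:conc} and symmetry,
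\begin{equation}\label{eq:net}
\frac1n\big|\E\log Z_{D'}-\E\log Z_D\big|\le M\eps^2+\frac{\log|\mathcal N|}n+CM\sqrt{\frac{\log|\mathcal N|}n}.
\end{equation}

Now obtain $D'$ from $D$ by raising its $\lceil\alpha n\rceil$ largest entries to the maximum entry, and raising $o(n)$ of its smallest entries so that the minimum converges to $\min\supp(\mu_D)$. Then $D'$ has no outliers, so $n^{-1}\E\log Z_{D'}$ converges. The bound \eqref{eq:net} tends to zero as $n\to\infty$, then $\alpha\to0$, then $\eps\to0$. Hence $n^{-1}\E\log Z_D$ converges as well. As $\alpha\to0$, the R-transform of $D'$ tends to \eqref{eq:R} uniformly on $[0,1]$, which identifies the limit for $h=0$. Almost sure convergence follows from \eqref{eq:conc}.
\end{proof}

\end{document}
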